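\documentclass[11pt,leqno]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ls}{\leqslant}
\newcommand{\gr}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\vrad}{vrad}

\begin{document}
\small

\title{\bf Gaussian universality for log-concave random polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
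\maketitle

\begin{abstract}\footnotesize
Let $K_N$ be the convex hull of $N>n$ independent points with an isotropic log-concave distribution on $\R^n$. We show that the expected volume of $K_N$ differs from that of the Gaussian polytope by a factor of at most $(eN/n)^C$, where $C$ is an absolute constant. Earlier estimates lose a factor $C^n$. Combined with the recent sharp bound for isotropic constants, this proves the simplex conjecture in Sylvester's problem up to an absolute constant for $N\ls 2n$, and asymptotically, at the level of volume radii, for all $N=e^{o(n)}$. In the same range the expected number of facets is also Gaussian on the exponential scale. The proof rests on an exact formula for the expected volume in terms of Ulam floating bodies, and on a uniform Laplace approximation for the Cram\'er transform.
\end{abstract}

\section{Introduction}

This article concerns the size of the random polytope $K_N=\conv\{X_1,\ldots,X_N\}$, where $N>n$ and the $X_i$ are independent random vectors with a log-concave distribution $\mu$ on $\R^n$. We set
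$$V(\mu,N)=\E|K_N|.$$
It is known from \cite{BGP} and \cite{GT} that $\E[\mu(K_N)]$ is close to $0$ for $N\ls e^{cn}$ and close to $1$ for $N\gr e^{Cn\ln n}$. The main objects in these works are the Cram\'er transform
$$\Lambda_\mu^\ast(x)=\sup_{\xi\in\R^n}\{\ip{x}{\xi}-\Lambda_\mu(\xi)\},\qquad \Lambda_\mu(\xi)=\ln\int_{\R^n}e^{\ip{\xi}{y}}\,d\mu(y),$$
its level sets $B_s(\mu)=\{\Lambda_\mu^\ast\ls s\}$, and the half-space depth $\varphi_\mu(x)$, which is the infimum of the measures of the closed half-spaces that contain $x$. Giannopoulos and Tziotziou \cite{GT} relate the level sets of these functions to each other, and to the centroid bodies, by nearly sharp inclusions.

We ask how large $K_N$ is below the threshold, and which distribution makes it largest. An inclusion up to a factor $1+\eps$ determines a volume only up to $e^{\eps n}$, and as far as we know all general estimates for $V(\mu,N)$ have an exponential uncertainty of this kind. The results of Dafnis, Giannopoulos and Tsolomitis \cite{DGT}, Paouris \cite{Pa} and Klartag and E.~Milman \cite{KM}, together with the solution of the slicing problem by Klartag and Lehec \cite{KL}, give $V(\mu,N)^{1/n}\approx\sqrt{\ln(eN/n)/n}$ for isotropic $\mu$ and $Cn\ls N\ls e^n$. Our main result determines the volume itself. We write $\gamma_n$ for the standard Gaussian measure.

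\begin{theorem}\label{th:volume}
There is an absolute constant $C>0$ such that, for every log-concave probability measure $\mu$ on $\R^n$ and every $N>n$,
$$\Big(\frac{eN}{n}\Big)^{-C}\ls\frac{V(\mu,N)}{\sqrt{\det\Cov(\mu)}\;V(\gamma_n,N)}\ls\Big(\frac{eN}{n}\Big)^{C}.$$
\end{theorem}

For $N\ls 2n$, therefore, the covariance matrix determines the expected volume up to a constant that does not depend on the dimension. For $N=e^{o(n)}$ the volume radius is asymptotic to the Gaussian one. A power of $N/n$ cannot be avoided in general (see Remark~\ref{rem:sharp}).

Sylvester's problem asks for the extremal values of $\mathcal S(K,N)=V(\mu_K,N)/|K|$, where $\mu_K$ is the uniform probability measure on a convex body $K\subset\R^n$. Ellipsoids give the minimum \cite{Gr}. The \emph{simplex conjecture} asserts that the maximum is attained by the simplex $S_n$. It is known in the plane, by work of Blaschke for $N=3$ and of Dalla and Larman \cite{DL} and Giannopoulos \cite{Gi} for all $N$. B\'ar\'any and Buchta \cite{BB} verified it when $N$ is large enough depending on $K$. For $N=n+1$ the second moment of $|K_N|/|K|$ is a fixed multiple of $L_K^{2n}$, where $L_K=(\det\Cov(\mu_K))^{1/2n}|K|^{-1/n}$ is the isotropic constant. A recent preprint of OpenAI \cite{OA} proves that
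\begin{equation}\label{eq:strong-slicing}
L_K\ls L_{S_n}\quad\text{for every convex body }K\subset\R^n,
\end{equation}
which settles this second-moment version. Theorem~\ref{th:volume} transfers the information to the expected volume, for any number of points.

\begin{theorem}\label{th:simplex}
For every convex body $K$ in $\R^n$ and every $N>n$ we have
$$\mathcal S(K,N)\ls\Big(\frac{eN}{n}\Big)^{C}\Big(\frac{L_K}{L_{S_n}}\Big)^n\mathcal S(S_n,N).$$
Hence, by \eqref{eq:strong-slicing}, $\sup_K\mathcal S(K,N)\ls(eN/n)^C\mathcal S(S_n,N)$. In particular,
$$\sup_K\mathcal S(K,N)^{1/n}=(1+o(1))\,\mathcal S(S_n,N)^{1/n}\qquad\text{if }n\to\infty\text{ and }N=e^{o(n)}.$$
\end{theorem}

We do not prove the exact simplex conjecture. For $N=e^{o(n)}$, Theorem~\ref{th:simplex} reduces it to bodies with $L_K=(1-o(1))L_{S_n}$. Inequality \eqref{eq:strong-slicing} is used nowhere else in the article.

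The combinatorial complexity of $K_N$ is universal too. Let $F(\mu,N)$ be the expected number of facets of $K_N$. For the Gaussian case in high dimensions see \cite{BLR}, and for recent work on log-concave models with many facets see \cite{BP}.

\begin{theorem}\label{th:facets}
For every log-concave probability measure $\mu$ on $\R^n$ and every $n<N\ls e^n$,
$$\Big|\ln\frac{F(\mu,N)}{F(\gamma_n,N)}\Big|\ls C\sqrt{n\ln(eN/n)}.$$
\end{theorem}

The proofs use one more family of convex bodies. For $0<\delta\ls1$ let
$$M_\delta(\mu)=\Big\{\int_{\R^n}x\,u(x)\,d\mu(x):\ 0\ls u\ls 1/\delta,\ \int_{\R^n}u\,d\mu=1\Big\}.$$
The boundary of this body consists of the barycenters of the caps of measure $\delta$. It is known as the Ulam floating body \cite{HSW}, or as a zonoid trimmed region \cite{KoM}. Our first step is an identity.

\begin{theorem}\label{th:identity}
For every log-concave probability measure $\mu$ on $\R^n$ and every $N>n$,
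$$V(\mu,N)=(N-n)\binom Nn\int_0^1\delta^n(1-\delta)^{N-n-1}|M_\delta(\mu)|\,d\delta.$$
\end{theorem}

For $N=n+1$ this is the formula of Koshevoy and Mosler \cite{KoM} for the volume of the lift zonoid. We are not aware of a reference for the general case. It reduces Theorem~\ref{th:volume} to the following deterministic statement.

\begin{theorem}\label{th:ulam}
For every isotropic log-concave probability measure $\mu$ on $\R^n$ and every $0<\delta\ls\frac12$,
$$\delta^{C}\,|M_\delta(\gamma_n)|\ls|M_\delta(\mu)|\ls\delta^{-C}\,|M_\delta(\gamma_n)|.$$
\end{theorem}

When $\delta\gr e^{-c\sqrt n}$ we show that the boundary of $M_\delta(\mu)$ is almost umbilical. This reverses Urysohn's inequality up to a factor $\delta^C$, and it remains to compute a mean width. For smaller $\delta$ the mean width is too sensitive to exceptional directions, and we work with the Cram\'er transform instead. For this we prove that Laplace's method applies to $\Lambda_\mu^\ast$ with an error that is uniform in $\mu$.

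\begin{theorem}\label{th:cramer}
For every isotropic log-concave probability measure $\mu$ on $\R^n$ and all $\eps,s>0$,
\begin{equation}\label{eq:laplace}
\Big|\ln\int_{\R^n}e^{-\Lambda_\mu^\ast(x)/\eps}\,dx-\frac n2\ln(2\pi\eps)\Big|\ls Cn\eps
\end{equation}
and
\begin{equation}\label{eq:level}
\Big|\ln\frac{|B_s(\mu)|}{|B_s(\gamma_n)|}\Big|\ls C\big(s+\ln(n+1)\big).
\end{equation}
\end{theorem}

The main external input is the Kannan--Lov\'asz--Simonovits inequality, which was recently proved (see \cite{BKL} and \cite{BK}). We use it mostly for quadratic forms, a case settled earlier by Letwin \cite{Le}. Section~\ref{sec:2} collects the facts we need on tilts and sections and contains the proof of Theorem~\ref{th:identity}. Theorems~\ref{th:cramer} and~\ref{th:ulam} are proved in Sections~\ref{sec:3} and~\ref{sec:4}, and the results on random polytopes are derived in Section~\ref{sec:5}.

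\section{Tilts, sections and floating bodies}\label{sec:2}

The letters $c,C,c_1,\ldots$ denote positive absolute constants, and the constants implied by $\approx$ and $O(\cdot)$ are also absolute. We write $|\cdot|$ for volume and for the Euclidean norm, $\|\cdot\|$ for the Hilbert--Schmidt norm, $\omega_n=|B_2^n|$ and $\vrad(K)=(|K|/\omega_n)^{1/n}$. The uniform probability measure on $S^{n-1}$ is $\sigma$, and $d\theta=n\omega_n\,d\sigma$. Log-concave measures are assumed full-dimensional, and $\mu$ is isotropic if it is centered and $\Cov(\mu)=I$. We refer to \cite{BGVV} and \cite{Sch} for background.

We set $\ell(\mu)=\frac12\ln\det\Cov(\mu)$. Relative entropy is denoted by $D(\nu\|\mu)$, and $\Ent(Z)=-\int f\ln f$ if $Z$ has density $f$. The Gibbs variational principle gives
\begin{equation}\label{eq:gibbs}
\ln\int_{\R^n}e^{-\psi}=\sup_Z\{\Ent(Z)-\E\psi(Z)\}\qquad\text{and}\qquad\Lambda_\mu^\ast({\rm bar}(\nu))\ls D(\nu\|\mu).
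\end{equation}
The Kannan--Lov\'asz--Simonovits inequality \cite{BKL,BK} states that
\begin{equation}\label{eq:KLS}
\Var_\mu(u)\ls C\,\|\Cov(\mu)\|_{\rm op}\int_{\R^n}|\nabla u|^2\,d\mu
\end{equation}
for every log-concave $\mu$ and every locally Lipschitz $u$. A Poincar\'e inequality implies exponential concentration. Thus, for an isotropic log-concave $X$, a symmetric matrix $P$ and $0\ls\lambda\ls c$,
\begin{equation}\label{eq:shell}
\Var\ip{PX}{X}\ls C\|P\|^2,\qquad\E|X|\gr\sqrt n\,(1-C/n),\qquad\E e^{\lambda(|X|-\sqrt n)}\ls e^{C\lambda^2}.
\end{equation}
We also use the standard fact that an isotropic log-concave density $f$ on $\R$ or $\R^2$ satisfies
\begin{equation}\label{eq:planar}
c\,\mathbf 1_{\{|y|\ls c\}}\ls f(y)\ls Ce^{-c|y|}.
\end{equation}

We call $\mu$ \emph{regular} if it is the convolution of a compactly supported log-concave probability measure with a nondegenerate Gaussian. This class is closed under affine maps, marginals, and multiplication of the density by $e^{\ip{\xi}{x}-s|x|^2/2}$, $s\gr0$. A regular measure has a smooth positive density. The Hessian of its log-Laplace transform is bounded above and below, and all higher derivatives are bounded. This justifies the differentiations and integrations by parts below.

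Given any log-concave $\mu$, condition it on $kB_2^n$ and convolve with the Gaussian of covariance $k^{-2}I$. As $k\to\infty$, these regular measures converge to $\mu$ in total variation and with all moments. Their log-Laplace transforms converge pointwise, so their Cram\'er transforms epi-converge. All the quantities in our theorems then pass to the limit, and they transform in the obvious way under affine maps. \emph{From now on we may therefore assume that $\mu$ is regular and isotropic.} We write $\Lambda=\Lambda_\mu$ and let $X$ have law $\mu$.

\subsection{Exponential tilts}

Let $d\mu_\xi(y)=e^{\ip{\xi}{y}-\Lambda(\xi)}d\mu(y)$. Its barycenter is $x=\nabla\Lambda(\xi)$ and its covariance is $A=A(\xi)=\nabla^2\Lambda(\xi)$. The map $\xi\mapsto x$, whose use in this subject goes back to Klartag \cite{Kl}, is a diffeomorphism of $\R^n$. We have $\nabla\Lambda^\ast(x)=\xi$, $\nabla^2\Lambda^\ast(x)=A^{-1}$ and $D(\mu_\xi\|\mu)=\Lambda^\ast(x)$.

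Let $Y=A^{-1/2}(X_\xi-x)$, where $X_\xi$ has law $\mu_\xi$. For $v\in\R^n$ and symmetric $P$ define
$$T_v=\E[\ip{Y}{v}\,Y\otimes Y],\qquad T^\ast P=\E[\ip{PY}{Y}\,Y],\qquad Q(P)=\E[(\ip{PY}{Y}-\tr P)\,Y\otimes Y]-2P.$$
Since $Y$ is isotropic and log-concave, \eqref{eq:shell} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:cumulants}
\|T_v\|\ls C|v|,\qquad|T^\ast P|\ls C\|P\|,\qquad\|Q(P)\|\ls C\|P\|.
\end{equation}
The derivatives of $\Lambda$ are the cumulants of $\mu_\xi$. Hence, with $w=A^{1/2}v$,
\begin{equation}\label{eq:derivatives}
\partial_vA=A^{1/2}T_wA^{1/2},\qquad\partial_v^2A=A^{1/2}Q(w\otimes w)A^{1/2},\qquad|\partial_v\ln\det A|=|\ip{T^\ast I}{w}|\ls C\sqrt n\,|w|.
\end{equation}

The next lemma is a lower bound of Bahadur--Rao type. Other comparisons of the depth with the Cram\'er transform can be found in \cite{BC,GT,Paf}.

\begin{lemma}\label{lem:depth}
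If $n\gr2$ and $x=\nabla\Lambda(\xi)$ then $\varphi_\mu(x)\gr c\,e^{-\Lambda^\ast(x)}/(1+|A^{1/2}\xi|)$.
\end{lemma}

\begin{proof}
Let $H$ be a half-space with $x$ on its boundary, and let $\eta=A^{1/2}\xi$. Then
$$\mu(H)=e^{-\Lambda^\ast(x)}\,\E\big[e^{-\ip{\eta}{Y}}\mathbf 1_{\{\ip{Y}{u}\gr0\}}\big]$$
for some unit vector $u$. Project $Y$ onto a plane that contains $\eta$ and $u$. In this plane the set $\{|y|\ls c,\ |\ip{\eta}{y}|\ls1\}$ is symmetric and has area at least $c'/(1+|\eta|)$. Half of it lies in $\{\ip{y}{u}\gr0\}$, and \eqref{eq:planar} completes the proof.
\end{proof}

\subsection{Hyperplane sections}

For $\theta\in S^{n-1}$ let $g_\theta$ be the density of $\ip{X}{\theta}$, and let $p_\theta(t)=\Prob(\ip{X}{\theta}>t)$. Let $\mu_{\theta,t}$ be the law of $X$ conditioned on $\ip{X}{\theta}=t$. We denote its barycenter by $b_\theta(t)$ and its covariance, an operator on $\theta^\perp$, by $\Gamma_\theta(t)$. Applying \eqref{eq:planar} to the marginals of dimension one and two, and using the log-concavity of $p_\theta$ and $1-p_\theta$, we get
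\begin{equation}\label{eq:crude}
g_\theta(t)\big(1+|b_\theta(t)|+\|\Gamma_\theta(t)\|_{\rm op}\big)\ls C,\qquad g_\theta(t)\gr c\min\{p_\theta(t),1-p_\theta(t)\}.
\end{equation}
The proof of the next lemma follows an idea of Eldan and Klartag \cite{EK}.

\begin{lemma}\label{lem:section}
For every $\theta\in S^{n-1}$ we have $|b_\theta(0)|\ls C$, $cI\ls\Gamma_\theta(0)\ls CI$ and $\|\Gamma_\theta(0)-I\|\ls C$.
\end{lemma}

\begin{proof}
The first two assertions follow from \eqref{eq:planar}. For the third, let $P\gr0$ satisfy $P\theta=0$ and $\|P\|=1$, and set $u(y)=\ip{Py}{y}$. Let $a=\tr P$ and $a_0$ be the means of $u$ under $\mu$ and $\mu_{\theta,0}$. By \eqref{eq:KLS}, $u$ has variance at most $C$ under both measures. It suffices to show that $|a-a_0|\ls C$, since a symmetric operator can be split into its positive and negative parts.

The function $m(t,s)=g_\theta(t)\,\mu_{\theta,t}(u\ls s)$ is log-concave by Pr\'ekopa's theorem. By \eqref{eq:planar} and Chebyshev's inequality there are an absolute constant $L$ and points $t_-\ls-c$, $t_+\gr c$ such that $m(t_\pm,a+L)\gr c$ and $m(0,a_0+L)\gr c$. Interpolating between $t_-$ and $t_+$ we get $m(0,a+L)\gr c$, and so $a_0\ls a+C$ by Chebyshev's inequality. If $a_0<a$, interpolation between $0$ and $t_+$ gives $m(t,\frac{a+a_0}2+L)\gr c$ for $0\ls t\ls t_+/2$. Integrating in $t$ we obtain $\mu(u\ls\frac{a+a_0}2+L)\gr c'$, and hence $a-a_0\ls C$.
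\end{proof}

Every section is a central section of a tilt. Indeed, given $\theta$ and $t$, there is a unique $s$ with $\ip{\nabla\Lambda(s\theta)}{\theta}=t$, and $\mu$ and $\mu_{s\theta}$ have the same conditional law on the hyperplane $\{\ip{y}{\theta}=t\}$. Therefore, with $A=A(s\theta)$,
\begin{equation}\label{eq:transfer}
b_\theta(t)=\nabla\Lambda(s\theta)+A^{1/2}b',\qquad\Gamma_\theta(t)=A^{1/2}\Gamma'A^{1/2}.
\end{equation}
Here $b'$ and $\Gamma'$ belong to a central section of an isotropic measure, so Lemma~\ref{lem:section} applies to them. The operators are extended by zero in the normal direction.

\subsection{Ulam floating bodies and the expected volume}

Write $M_\delta=M_\delta(\mu)$, and define $t_\delta(\theta)$ by $p_\theta(t_\delta(\theta))=\delta$. The support function of $M_\delta$ is
\begin{equation}\label{eq:support}
h_{M_\delta}(\theta)=\frac1\delta\int_0^\delta t_u(\theta)\,du=\min_{t\in\R}\Big\{t+\frac1\delta\,\E(\ip{X}{\theta}-t)_+\Big\},
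\end{equation}
and the minimum is attained at $t=t_\delta(\theta)$. Since $h_{M_\delta}\gr t_\delta$ and $\mu$ is centered,
\begin{equation}\label{eq:inclusion}
\{\varphi_\mu\gr\delta\}\subseteq M_\delta\qquad\text{and}\qquad\delta M_\delta=-(1-\delta)M_{1-\delta}.
\end{equation}
Let $\mathcal I(\delta)$ be the value of the standard Gaussian density on $\R$ at its upper $\delta$-quantile. Then $\delta M_\delta(\gamma_n)=\mathcal I(\delta)B_2^n$.

Set $M(q)=M_{e^{-q}}$. The function $q\mapsto t_{e^{-q}}(\theta)$ is concave, being the inverse of the increasing convex function $-\ln p_\theta$. By \eqref{eq:support},
\begin{equation}\label{eq:concave}
q\mapsto h_{M(q)}(\theta)=\int_0^\infty t_{e^{-q-u}}(\theta)\,e^{-u}du\quad\text{is concave and increasing, and vanishes at }q=0.
\end{equation}
Also, $h_{M_{1/2}}(\theta)=\E|\ip{X}{\theta}-t_{1/2}(\theta)|\approx1$. It follows that
\begin{equation}\label{eq:balls}
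cB_2^n\subseteq M(q)\subseteq Cq\,B_2^n\qquad(q\gr\ln2).
\end{equation}

Next we differentiate in $\theta$. We have $\nabla_\theta p_\theta(t)=g_\theta(t)b_\theta(t)$, and hence $\nabla t_\delta(\theta)=b_\theta(t_\delta(\theta))$. By \eqref{eq:support}, $\nabla h_{\delta M_\delta}(\theta)=\E[X\mathbf 1_{\{\ip{X}{\theta}>t_\delta(\theta)\}}]$. Differentiating once more gives Dupin's classical formula
\begin{equation}\label{eq:dupin}
\nabla^2h_{\delta M_\delta}(\theta)\big|_{\theta^\perp}=g\,\Gamma,\qquad\text{where }g=g_\theta(t_\delta(\theta)),\quad\Gamma=\Gamma_\theta(t_\delta(\theta)).
\end{equation}
So the surface area measure of $\delta M_\delta$ is $g^{n-1}\det\Gamma\,d\theta$. Since $\partial_\delta h_{\delta M_\delta}=t_\delta$, the first variation formula for the volume yields
\begin{equation}\label{eq:variation}
\frac d{d\delta}|\delta M_\delta|=\int_{S^{n-1}}t_\delta(\theta)\,g^{n-1}\det\Gamma\,d\theta.
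\end{equation}

\begin{proof}[Proof of Theorem~$\ref{th:identity}$]
Almost surely $K_N$ is simplicial. For a facet $\Phi$ let $\theta_\Phi$ be its outer unit normal, $t_\Phi=h_{K_N}(\theta_\Phi)$, and $|\Phi|$ its $(n-1)$-dimensional volume. The affine Blaschke--Petkantschin formula \cite[Theorem~7.2.7]{SW} gives, for every function $\chi$ for which the left-hand side converges absolutely,
\begin{equation}\label{eq:BP}
\E\sum_\Phi\chi(t_\Phi,|\Phi|)=\binom Nn(n-1)!\int_{S^{n-1}}\int_\R(1-p_\theta(t))^{N-n}g_\theta(t)^n\,\E\big[v\,\chi(t,v)\big]\,dt\,d\theta.
\end{equation}
Here $v$ is the volume of the simplex spanned by $n$ independent points with law $\mu_{\theta,t}$. Expanding the square of the determinant gives $\E v^2=\frac n{(n-1)!}\det\Gamma_\theta(t)$. We take $\chi(t,v)=tv/n$, so that the sum equals $|K_N|$, and substitute $\delta=p_\theta(t)$. By \eqref{eq:variation},
$$V(\mu,N)=\binom Nn\int_0^1(1-\delta)^{N-n}\frac d{d\delta}|\delta M_\delta|\,d\delta.$$
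Since $|\delta M_\delta|$ tends to $0$ at both endpoints, integration by parts completes the proof.
\end{proof}

\section{Level sets of the Cram\'er transform}\label{sec:3}

In this section we prove Theorem~\ref{th:cramer}. We construct test distributions that bound the integrals of $e^{-\Lambda^\ast/\eps}$ and $e^{-\Lambda/\eps}$ from below. The Blaschke--Santal\'o inequality turns the second bound into an upper bound for the first integral, once we control the position of the barycenter.

The first construction is Eldan's stochastic localization \cite{El}, in the form of \cite{LV}. The comparison of entropy and covariance along this process is familiar from work on the slicing problem, such as \cite{KL}.

\begin{lemma}\label{lem:channel}
Let $\nu$ be regular and let $\eps>0$. There is a random vector $Z$ with $\E Z={\rm bar}(\nu)$ such that
$$\Ent(Z)\gr\frac n2\ln(2\pi e\eps)+\ell(\nu)-Cn\eps\qquad\text{and}\qquad\E\Lambda_\mu^\ast(Z)\ls D(\nu\|\mu)+\frac{n\eps}2.$$
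\end{lemma}

\begin{proof}
The assertion is affinely invariant, and we do not use that $\mu$ is isotropic, so we may assume that $\nu$ is isotropic. Let $X'$ have law $\nu$ and set $Y_t=tX'+W_t$, where $W$ is an independent Brownian motion. The conditional law $\nu_t$ of $X'$ given $Y_t$ is proportional to $e^{\ip{Y_t}{y}-t|y|^2/2}d\nu(y)$. Let $Z={\rm bar}(\nu_\eps)$ and $A_t=\Cov(\nu_t)$. By \eqref{eq:gibbs}, the chain rule, and the bound for the mutual information of a Gaussian channel,
$$\E\Lambda_\mu^\ast(Z)\ls\E D(\nu_\eps\|\mu)=D(\nu\|\mu)+I(X';Y_\eps)\ls D(\nu\|\mu)+\frac n2\ln(1+\eps).$$
The vector $Z$ is an injective function of $Y_\eps$ with derivative $A_\eps$. Hence
$$\Ent(Z)=\Ent(Y_\eps)+\E\ln\det A_\eps\gr\frac n2\ln(2\pi e\eps)+\E\ln\det A_\eps.$$
The covariance satisfies $dA_t=\sum_iA_t^{1/2}T_{A_t^{1/2}e_i}A_t^{1/2}\,d\widetilde W_t^i-A_t^2\,dt$, where $\widetilde W$ is a Brownian motion and $T$ is computed for $\nu_t$ (see \cite{LV}). In particular, $\E\tr A_t\ls n$. It\^o's formula and \eqref{eq:cumulants} give
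$$\frac d{dt}\E\ln\det A_t=-\E\tr A_t-\frac12\E\sum_i\|T_{A_t^{1/2}e_i}\|^2\gr-C\,\E\tr A_t\gr-Cn,$$
and the lemma follows.
\end{proof}

A Gaussian vector is not a suitable test distribution for $\Lambda$, because it ignores the directions in which $\mu$ has heavy tails. We use instead a Gaussian in Minty's parametrization of the graph of $\nabla\Lambda$.

\begin{lemma}\label{lem:minty}
For every $\eps>0$ we have $\ln\int_{\R^n}e^{-\Lambda/\eps}\gr\frac n2\ln(2\pi\eps)-Cn\eps$.
\end{lemma}

\begin{proof}
Define $\xi=\xi(y)$ by $\xi+\nabla\Lambda(\xi)=2y$. Then $\xi=\nabla u(y)$, where
$$u(y)=\max_\eta\Big\{\ip{y}{\eta}-\frac14|\eta|^2-\frac12\Lambda(\eta)\Big\},$$
and $J:=\nabla^2u(y)=2(I+A)^{-1}$ with $A=A(\xi(y))$. Note that $u(0)=0$ and $J(0)=I$. We claim that, with the Laplacian taken in $y$,
\begin{equation}\label{eq:laplacians}
\Delta\ln\det J\gr-Cn\qquad\text{and}\qquad\Delta\tr J\ls Cn.
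\end{equation}
The matrices $W=A^{1/2}J$ and $P=A(I+A)^{-1}$ both lie between $0$ and $I$. Let $w_i=We_i$. By \eqref{eq:derivatives},
$$\partial_{y_i}A=A^{1/2}T_{w_i}A^{1/2},\qquad\partial_{y_i}J=-\tfrac12WT_{w_i}W.$$
It follows that $A^{1/2}\Delta\xi=A^{1/2}\sum_i(\partial_{y_i}J)e_i=-P\,T^\ast(W^2)=:z$. Hence
$$\Delta A=A^{1/2}RA^{1/2},\qquad\text{where }R=Q(W^2)+T_z.$$
By \eqref{eq:cumulants} we have $|z|\ls C\sqrt n$, $\|R\|\ls C\sqrt n$ and $\sum_i\|T_{w_i}\|^2\ls Cn$. The claim now follows from
$$\Delta\ln\det J=-\tr(PR)+\sum_i\tr(PT_{w_i}PT_{w_i}),\qquad\Delta J=-\tfrac12WRW+\sum_iWT_{w_i}PT_{w_i}W.$$

Let $G$ be a standard Gaussian vector, $y=\sqrt\eps\,G$ and $m(s)=\E\tr J(\sqrt s\,G)$. By \eqref{eq:laplacians} and the heat equation, $\E\ln\det J(y)\gr-Cn\eps$ and $m'\ls Cn$. The first inequality gives
$$\Ent(\xi(y))\gr\frac n2\ln(2\pi e\eps)-Cn\eps.$$
From the definition of $u$,
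$$\Lambda(\xi(y))=\tfrac12|y|^2+\ip{y}{\nabla u(y)}-2u(y)-\tfrac12|y-\xi(y)|^2.$$
Moreover, $\E\ip{y}{\nabla u(y)}=\eps\,m(\eps)$ and $2\,\E u(y)=\int_0^\eps m(s)\,ds$. Therefore $\E\Lambda(\xi(y))\ls n\eps/2+Cn\eps^2$, and we conclude with \eqref{eq:gibbs}.
\end{proof}

For $x=\nabla\Lambda(\xi)$ we write $\ell(x)=\ell(\mu_\xi)$ and define
$$\Psi_\eps(x)=\sup\big\{\Ent(Z)-\eps^{-1}\E\Lambda^\ast(Z):\ \E Z=x\big\}.$$
This is a concave function of $x$, because entropy is concave under mixtures.

\begin{lemma}\label{lem:local}
For all $x\in\R^n$ and $\eps>0$ we have $\Psi_\eps(x)=\frac n2\ln(2\pi\eps)+\ell(x)-\Lambda^\ast(x)/\eps+O(n\eps)$.
\end{lemma}

\begin{proof}
The lower bound is Lemma~\ref{lem:channel} with $\nu=\mu_\xi$. For the upper bound note that
$$\Lambda_{\mu_\xi}^\ast(z)=\Lambda^\ast(z)-\Lambda^\ast(x)-\ip{\xi}{z-x},$$
and that the last term has mean zero when $\E Z=x$. Replacing $\mu$ by the isotropic image of $\mu_\xi$, we may therefore assume that $x=0$.

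Choose $\eta$ so that $e^{-\psi}$ has barycenter $0$, where $\psi=\Lambda^\ast/\eps-\ip{\eta}{\cdot}$. For such $\psi$ the functional Blaschke--Santal\'o inequality \cite{AKM} states that $\int e^{-\psi}\int e^{-\psi^\ast}\ls(2\pi)^n$. Here $\psi^\ast(y)=\Lambda(\eps(y+\eta))/\eps$. Hence, by \eqref{eq:gibbs} and Lemma~\ref{lem:minty},
$$\Psi_\eps(0)\ls\ln\int_{\R^n}e^{-\psi}\ls n\ln(2\pi\eps)-\ln\int_{\R^n}e^{-\Lambda/\eps}\ls\frac n2\ln(2\pi\eps)+Cn\eps.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:cramer}$]
We first show that
\begin{equation}\label{eq:det-tilt}
\ell(x)\ls C\sqrt{n\Lambda^\ast(x)}.
\end{equation}
Let $x\ne0$ and $\phi(s)=\Lambda^\ast(sx)$. By \eqref{eq:derivatives}, $|\frac d{ds}\ell(sx)|\ls C\sqrt{n\phi''(s)}$. By the Cauchy--Schwarz inequality and the convexity of $\phi$,
$$\int_0^{1/2}\sqrt{\phi''(s)}\,ds\ls\sqrt{\phi'(1/2)/2}\ls\sqrt{\phi(1)}.$$
Thus $\ell(x/2)\ls C\sqrt{n\Lambda^\ast(x)}$. To pass from $x/2$ to $x$ we use the inequality $\Psi_\eps(x)+\Psi_\eps(0)\ls2\Psi_\eps(x/2)$. By Lemma~\ref{lem:local} it implies
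$$\ell(x)\ls2\ell(x/2)+\Lambda^\ast(x)/\eps+Cn\eps$$
for every $\eps>0$. The choice $\eps=\sqrt{\Lambda^\ast(x)/n}$ proves \eqref{eq:det-tilt}.

By \eqref{eq:gibbs} we have $\ln\int e^{-\Lambda^\ast/\eps}=\sup_x\Psi_\eps(x)$. The function $\ell-\Lambda^\ast/\eps$ vanishes at $0$, and it is at most $Cn\eps$ by \eqref{eq:det-tilt}. So \eqref{eq:laplace} follows from Lemma~\ref{lem:local}.

For \eqref{eq:level} write $B_s=B_s(\mu)$, and recall that $|B_s(\gamma_n)|=\omega_n(2s)^{n/2}\approx n^{-1/2}(4\pi es/n)^{n/2}$. The upper bound follows from $|B_s|\ls e^{s/\eps}\int e^{-\Lambda^\ast/\eps}$ with $\eps=2s/n$. For the lower bound let $\beta$ be the left derivative at $s$ of the concave function $u\mapsto\ln|B_u|$. Since $B_s\subseteq\frac suB_u$ for $u<s$, we have $0\ls\beta\ls n/s$. With $\lambda=\beta+1/s$,
$$\int_{\R^n}e^{-\lambda\Lambda^\ast}=\lambda\int_0^\infty|B_u|e^{-\lambda u}du\ls|B_s|\,e^{-\beta s}(1+\beta s).$$
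Let $Z$ be given by Lemma~\ref{lem:channel} with $\nu=\mu$ and $\eps=2s/n$, so that $\E\Lambda^\ast(Z)\ls s$. Then \eqref{eq:gibbs} gives
$$\frac n2\ln\frac{4\pi es}n-Cs\ls\Ent(Z)\ls\lambda s+\ln\int_{\R^n}e^{-\lambda\Lambda^\ast}\ls\ln|B_s|+1+\ln(n+1).\qedhere$$
\end{proof}

\begin{corollary}\label{cor:det}
For any two regular measures $\mu,\nu$ on $\R^n$ we have $\ell(\nu)-\ell(\mu)\ls C\sqrt{nD(\nu\|\mu)}$.
\end{corollary}

\begin{proof}
Assume that $\mu$ is isotropic. Lemma~\ref{lem:channel}, \eqref{eq:gibbs} and \eqref{eq:laplace} give $\ell(\nu)\ls D(\nu\|\mu)/\eps+Cn\eps$. It remains to optimize in $\eps$.
\end{proof}

\section{Volume of Ulam floating bodies}\label{sec:4}

In this section we prove Theorem~\ref{th:ulam}. Let $\delta=e^{-q}$, let $\varrho(q)=\vrad(M(q))$, and let $r(q)=\mathcal I(\delta)/\delta$ be the corresponding Gaussian radius. We must show that
\begin{equation}\label{eq:goal}
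\varrho(q)=r(q)\,e^{O(q/n)}\qquad(q\gr\ln2).
\end{equation}
In bounded dimension this follows from \eqref{eq:balls}. So we assume that $n$ is larger than a suitable absolute constant.

\subsection{Large caps}

Here we treat the range $\ln2\ls q\ls c_0\sqrt n$, where $c_0>0$ is a sufficiently small absolute constant. We start by showing that the tilts along most rays remain nearly isotropic.

\begin{lemma}\label{lem:rays}
There are $s_0\approx n^{1/4}$ and $\Theta\subseteq S^{n-1}$ with $\sigma(\Theta^c)\ls e^{-c\sqrt n}$ such that $\frac12I\ls A(s\theta)\ls\frac32I$ for all $\theta\in\Theta$ and $|s|\ls s_0$.
\end{lemma}

\begin{proof}
Let $E=A(\xi)-I$, $A_i=\partial_{\xi_i}A$ and $\psi(\xi)=\tr E^4$. On the set $\{\psi\ls1/16\}$ we have $\|E\|_{\rm op}\ls\frac12$, $\|E^3\|\ls1$ and $\tr E^2\ls\sqrt n$. There, \eqref{eq:cumulants} and \eqref{eq:derivatives} give $\|\partial_vA\|\ls C|v|$ and $\|\Delta A\|\ls C\sqrt n$. By the symmetry of third derivatives, $\sum_i|A_iv|^2=\|\partial_vA\|^2$, and hence $\sum_iA_i^2\ls CI$. Consequently, on this set,
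$$|\nabla\psi|\ls C,\qquad\Delta\psi\ls4\tr(E^3\Delta A)+12\tr\Big(E^2\sum_iA_i^2\Big)\ls C\sqrt n.$$
Run a Brownian motion from the origin until $\psi$ reaches $1/32$. Along it, $\psi$ has drift at most $C\sqrt n$, and its quadratic variation grows at rate at most $C$. The exponential martingale inequality shows that
$$\Prob\big(\psi(uG)\gr1/32\big)\ls e^{-c_1\sqrt n}\qquad\text{for all }0\ls u\ls u_0:=c_1n^{-1/4}.$$
Set $s_0=u_0\sqrt n/2$, and call $\theta$ bad if $\psi(s\theta)\gr1/16$ for some $s\in[0,s_0]$. For bad $\theta$ the gradient bound shows that $\psi(s\theta)\gr1/32$ on a subinterval of $[0,s_0]$ of length at least $c$. Integrating the last estimate over $u$, we get
$$u_0e^{-c_1\sqrt n}\gr\frac c{2\sqrt n}\,\Prob\big(\sqrt n/2\ls|G|\ls2\sqrt n\big)\,\sigma(\text{bad}).$$
We take $\Theta$ to be the set of $\theta$ such that neither $\theta$ nor $-\theta$ is bad.
\end{proof}

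If $c_0$ is small enough then
\begin{equation}\label{eq:exceptional}
\sigma(\Theta^c)\ls\delta^2/n^2.
\end{equation}
Let $\theta\in\Theta$ and $|t|\ls s_0/2$. The number $s$ in \eqref{eq:transfer} has the sign of $t$ and satisfies $\frac23|t|\ls|s|\ls2|t|$. Since $\|\partial_\theta A\|\ls C$ along the ray, $\|A(s\theta)-I\|\ls C|t|$. So \eqref{eq:transfer} and Lemma~\ref{lem:section} give
\begin{equation}\label{eq:good-sections}
|b_\theta(t)|+\|\Gamma_\theta(t)-I\|\ls C(1+|t|),\qquad cI\ls\Gamma_\theta(t)\ls CI.
\end{equation}
Let $\tilde g$ be the density of $\ip{X_{s\theta}}{\theta}-t$. It is centered and its variance lies in $[\frac12,\frac32]$. Thus, by \eqref{eq:planar},
\begin{equation}\label{eq:hazard}
\frac{p_\theta(t)}{g_\theta(t)}=\frac1{\tilde g(0)}\int_0^\infty e^{-su}\tilde g(u)\,du\approx\frac1{1+t}\qquad(0\ls t\ls s_0/2).
\end{equation}
Integrating, we get $-\ln p_\theta(t)\approx1+t^2$ in this range. For small $c_0$ it follows that $t_\delta(\theta)\ls C\sqrt q\ls s_0/2$, and that $1+t_\delta(\theta)\approx\sqrt q$ whenever $t_\delta(\theta)\gr0$. If $t_\delta(\theta)<0$, then $q\approx1$ and $t_\delta(\theta)\gr t_{1/2}(\theta)\gr-1$, and we use \eqref{eq:crude} in place of \eqref{eq:hazard}. In both cases,
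\begin{equation}\label{eq:quantile}
|t_\delta(\theta)|\ls C\sqrt q\qquad\text{and}\qquad g_\theta(t_\delta(\theta))\approx\delta\sqrt q\qquad(\theta\in\Theta).
\end{equation}

Let $h=h_{M_\delta}$ and $w=\int h\,d\sigma$. The next lemma relies on the linear form of the almost-Schur lemma of De Lellis and Topping \cite{DT}: on average, the traceless part of the curvature controls the whole of it.

\begin{lemma}\label{lem:urysohn}
We have $w\approx\sqrt q$ and $e^{-Cq}\,\omega_nw^n\ls|M_\delta|\ls\omega_nw^n$.
\end{lemma}

\begin{proof}
The upper bound for the volume is Urysohn's inequality. Let $d=n-1$. For a smooth function $u$ on the sphere set $R_u=\nabla_S^2u+uI$. By \eqref{eq:dupin}, $R:=R_h=g\Gamma/\delta$. On $\Theta$, by \eqref{eq:good-sections} and \eqref{eq:quantile}, the eigenvalues of $R$ are of order $\sqrt q$, and its traceless part satisfies $\|R^\circ\|\ls(g/\delta)\|\Gamma-I\|\ls Cq$. On $\Theta^c$ we have $0\ls R\ls CI/\delta$ by \eqref{eq:crude}. Since $\int\tr R\,d\sigma=dw$, using \eqref{eq:exceptional} we get
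$$w\approx\sqrt q\qquad\text{and}\qquad\int\|R^\circ\|^2d\sigma\ls Cq^2.$$

If $u$ is a normalized spherical harmonic with eigenvalue $\lambda$, Bochner's formula gives
$$\int\|R_u\|^2d\sigma=(\lambda-d)(\lambda-1),\qquad\int(\tr R_u)^2d\sigma=(\lambda-d)^2.$$
Different harmonics are orthogonal for both forms, and $\lambda\gr d$ for the nonconstant ones. Hence $\int(\tr R_u)^2d\sigma\ls\int\|R_u\|^2d\sigma$ for every $u$ of mean zero. We apply this to $u=h-w$. Since $\|R_u\|^2=\|R^\circ\|^2+(\tr R_u)^2/d$, we obtain
$$\int\|R-wI\|^2d\sigma\ls2\int\|R^\circ\|^2d\sigma\ls Cq^2.$$
On $\Theta$ the eigenvalues of $R/w$ lie in $[c,C]$, so $\ln\det(R/w)\gr\tr(R/w-I)-C\|R/w-I\|^2$. The integral of $\tr(R/w-I)$ over the sphere is zero, and its integral over $\Theta^c$ is at most $C$. Therefore
$$\int_\Theta\ln\det(R/w)\,d\sigma\gr-Cq.$$
Finally, $h\gr c\gr c'w/\sqrt q$ by \eqref{eq:balls}. Jensen's inequality on $\Theta$ now gives
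$$|M_\delta|=\omega_n\int h\det R\,d\sigma\gr e^{-Cq}\omega_nw^n.\qedhere$$
\end{proof}

It remains to compute $w$ with relative precision $q/n$. The phenomenon behind this is the $1/n$ rate of Gaussian approximation for typical marginals, studied in \cite{BCG}.

\begin{lemma}\label{lem:width}
We have $w=r(q)\,e^{O(q/n)}$.
\end{lemma}

\begin{proof}
For a real random variable $Y$ with a density let
$$\mathrm m(Y)=\min_t\{t+\delta^{-1}\E(Y-t)_+\}=\max\{\E[Y\mid\mathcal A]:\Prob(\mathcal A)=\delta\}.$$
Let $\theta$ have law $\sigma$ and be independent of $X$. Set $\bar r=\mathrm m(\ip{X}{\theta})$, and let $\bar t\gr0$ be the upper $\delta$-quantile of $\ip{X}{\theta}$. By \eqref{eq:support}, $w\ls\bar r$.

For the reverse estimate put $\delta_\theta=p_\theta(\bar t)$, so that $\int\delta_\theta\,d\sigma=\delta$. For fixed $\theta$, \eqref{eq:support} gives
$$\delta h(\theta)\gr\E\big[\ip{X}{\theta}\mathbf 1_{\{\ip{X}{\theta}>\bar t\}}\big]-t_\delta(\theta)(\delta_\theta-\delta).$$
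Hence $w\gr\bar r-\delta^{-1}\Cov_\sigma(t_\delta,\delta_\theta)$. On $\Theta$ we have $p_\theta(C\sqrt q)\ls\delta/2$, so $\bar t\ls C\sqrt q$ by \eqref{eq:exceptional}. Recall that $\nabla t_\delta=b_\theta(t_\delta)$ and $\nabla\delta_\theta=g_\theta(\bar t)b_\theta(\bar t)$. On $\Theta$, \eqref{eq:good-sections}--\eqref{eq:quantile} bound these gradients by $C\sqrt q$ and $Cq\,\delta_\theta$ respectively. On $\Theta^c$, \eqref{eq:crude} bounds them by $C/\delta$ and $C$. The Poincar\'e inequality on the sphere and \eqref{eq:exceptional} give
$$\Var_\sigma(t_\delta)\ls\frac{Cq}n,\qquad\Var_\sigma(\delta_\theta)\ls\frac{Cq^2}n\big(\Var_\sigma(\delta_\theta)+\delta^2\big).$$
If $c_0$ is small, the second inequality yields $\Var_\sigma(\delta_\theta)\ls Cq^2\delta^2/n$. Thus $w\gr\bar r-Cq^{3/2}/n$. Since $w\approx\sqrt q$, we conclude that $w=\bar r\,e^{O(q/n)}$.

The variable $\ip{X}{\theta}$ is distributed as $\rho\zeta$, where $\rho=|X|/\sqrt n$ and $\zeta=\sqrt n\,\theta_1$ are independent. Let $a=\mathrm m(\zeta)$. We show that $\bar r=a\,e^{O(q/n)}$. This completes the proof, because the same estimate applies to $\gamma_n$, for which $\bar r=r(q)$.

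Let $u$ be the upper $\delta$-quantile of $\zeta$, so that $0\ls u\ls\sqrt{2q}$. Conditioning on $\{\zeta>u\}$ and using \eqref{eq:shell} gives $\bar r\gr a\,\E\rho\gr a(1-C/n)$. The density of $\zeta$ is proportional to $(1-x^2/n)^{(n-3)/2}$. It is decreasing for $x\gr0$, and it changes by a bounded factor on $[u,u+q^{-1/2}]$. So the conditional density of $\zeta$ given $\zeta>u$ is at most $C\sqrt q$. Hence $a-u\gr c/\sqrt q$ and
$$\lambda:=\frac a{a-u}\ls Cq.$$
The function $\phi(v)=\E(\zeta-v)_+$ is log-concave, with $\phi(u)=\delta(a-u)$ and $\phi'(u)=-\delta$. Therefore
$$\rho\,\phi(u/\rho)\ls\phi(u)\,\rho\,e^{(\lambda-1)(1-1/\rho)}\ls\phi(u)\,e^{\lambda(\rho-1)}.$$
Since $\lambda\ls Cc_0\sqrt n$, the last inequality in \eqref{eq:shell} gives
$$\bar r\ls u+\delta^{-1}\E[\rho\,\phi(u/\rho)]\ls u+(a-u)(1+C\lambda^2/n)=a(1+C\lambda/n).\qedhere$$
\end{proof}

Lemmas~\ref{lem:urysohn} and~\ref{lem:width} prove \eqref{eq:goal} for $q\ls c_0\sqrt n$.

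\subsection{Small caps}

Now fix $c_0$. The usual Gaussian tail estimates give $r(q)^2=2q-\ln q+O(1)$. In the range $q\gr c_0\sqrt n$ a bounded term can be absorbed in $O(q^2/n)$, but the term $\ln q$ cannot, so we must keep track of it. By \eqref{eq:level},
\begin{equation}\label{eq:vrad-B}
\vrad(B_s)^2=2s+O(s^2/n)\qquad(\ln n\ls s\ls n).
\end{equation}
Below, $c_2>0$ is a sufficiently small absolute constant.

\begin{lemma}\label{lem:lower}
If $c_0\sqrt n\ls q\ls2c_2n$ then $\varrho(q)^2\gr2q-\ln q-Cq^2/n$.
\end{lemma}

\begin{proof}
Let $q/2\ls s\ls q$. By \eqref{eq:level} we have $\ln|B_{2s}|-\ln|B_s|\gr n/4$ if $c_2$ is small. Since $u\mapsto\ln|B_u|$ is concave, $|B_{s-u}|\ls e^{-un/4s}|B_s|$ for $0\ls u\ls s$. Hence, for $x$ uniformly distributed in $B_s$,
$$\E(s-\Lambda^\ast(x))^2\ls32s^2/n^2.$$
Let $\xi=\nabla\Lambda^\ast(x)$ and $\tau(x)=|A^{1/2}\xi|$. The vector field $x\mapsto A\xi$ satisfies $\ip{A\xi}{\nabla\Lambda^\ast}=\tau^2$. By \eqref{eq:derivatives}, its divergence is
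$$n+\tr(A^{-1}\partial_\xi A)\ls n+C\sqrt n\,\tau,$$
where $\partial_\xi$ is the derivative in the direction $\xi$. The divergence theorem for the field $(s-\Lambda^\ast)A\xi$ on $B_s$ gives
$$\E\tau^2\ls\E\big[(s-\Lambda^\ast)(n+C\sqrt n\,\tau)\big]\ls Cs+\frac{Cs}{\sqrt n}(\E\tau^2)^{1/2}.$$
So $\E\tau^2\ls Cs$, and $\tau\ls C\sqrt q$ on a subset of $B_s$ of at least half its volume. Take $s=q-\frac12\ln q-C_1$ with a large absolute constant $C_1$. By Lemma~\ref{lem:depth} the points of this subset have depth at least $e^{-q}$, so they lie in $M(q)$ by \eqref{eq:inclusion}. Thus $|M(q)|\gr\frac12|B_s|$, and \eqref{eq:vrad-B} gives the assertion.
\end{proof}

The inclusion $M(q)\subseteq B_q$ misses the term $\ln q$. We recover it by averaging over about $\sqrt q$ consecutive levels.

\begin{lemma}\label{lem:average}
If $q\gr0$ and $m\gr1$ is an integer, then $\frac12\big(M(q)+M(q+m)\big)\subseteq B_s$, where $s=q+\frac m2-\ln(m+1)+2$.
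\end{lemma}

\begin{proof}
Fix $\theta$. The variable $U=p_\theta(\ip{X}{\theta})$ is uniform on $(0,1)$. Let $\nu$ be the probability measure whose density with respect to $\mu$ is
$$\frac1{m+1}\sum_{j=0}^me^{q+j}\mathbf 1_{\{U\ls e^{-q-j}\}}\ls\frac2{(m+1)U}.$$
Then
$$D(\nu\|\mu)\ls\ln\frac2{m+1}+\frac1{m+1}\sum_{j=0}^m\E\big[\ln(1/U)\mid U\ls e^{-q-j}\big]=\ln\frac2{m+1}+q+\frac m2+1.$$
So ${\rm bar}(\nu)\in B_s$ by \eqref{eq:gibbs}. By \eqref{eq:support} and \eqref{eq:concave},
$$h_{B_s}(\theta)\gr\ip{{\rm bar}(\nu)}{\theta}=\frac1{m+1}\sum_{j=0}^mh_{M(q+j)}(\theta)\gr\frac12\big(h_{M(q)}(\theta)+h_{M(q+m)}(\theta)\big).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:ulam}$]
We have already proved \eqref{eq:goal} for $q\ls c_0\sqrt n$. Let $c_0\sqrt n\ls q\ls c_2n$, $m=\lceil\sqrt q\,\rceil$ and $y=2q-\ln q$. Lemma~\ref{lem:lower} gives $\varrho(q)\gr\sqrt y-Cq^{3/2}/n$. Lemma~\ref{lem:average} and the Brunn--Minkowski inequality give $\varrho(q)\ls2\vrad(B_s)-\varrho(q+m)$. Using \eqref{eq:vrad-B}, and Lemma~\ref{lem:lower} at the level $q+m$, we get
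$$\varrho(q)\ls2\sqrt{y+m}-\sqrt{y+2m}+\frac{Cq^{3/2}}n\ls\sqrt y+\frac{Cm^2}{y^{3/2}}+\frac{Cq^{3/2}}n\ls\sqrt y+\frac{C'q^{3/2}}n.$$
Since $r(q)=\sqrt y+O(q^{3/2}/n)$, this proves \eqref{eq:goal} in this range.

Finally, let $q\gr q_1:=c_2n$. By \eqref{eq:concave}, both $\varrho(q)/\varrho(q_1)$ and $r(q)/r(q_1)$ lie in $[1,q/q_1]$. Hence $|\ln(\varrho(q)/r(q))|\ls C+\ln(q/q_1)\ls C'q/n$.
\end{proof}

\section{Applications and further remarks}\label{sec:5}

\subsection{Expected volume and Sylvester's problem}

We write $\delta_\ast=\min\{\delta,1-\delta\}$. The next lemma says that the integral in Theorem~\ref{th:identity} is not affected by caps of measure much smaller than $n/N$.

\begin{lemma}\label{lem:beta}
Let $N>n\gr1$, and let $\delta$ be a random variable on $(0,1)$ with density proportional to $\mathcal I(\delta)^n(1-\delta)^{N-n-1}$. Then $\E\delta_\ast^{-a}\ls(CN/n)^a$ for all $\frac12\ls a\ls\frac n2$.
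\end{lemma}

\begin{proof}
Let $t$ be the upper $\delta$-quantile of $\gamma_1$, so that $(\ln\mathcal I)'(\delta)=t/\mathcal I(\delta)$. By the inequalities for Mills' ratio, this is at least $\frac3{4\delta}$ if $t\gr2$, and it is always at least $-\frac1{1-\delta}$. Hence
$$(\ln\mathcal I)'(\delta)\gr\frac3{4\delta}-\frac{C_1}{1-\delta}\qquad(0<\delta<1).$$
Let $\alpha=\frac{3n}4+1$ and $\beta=(C_1+1)N$. Since $\mathcal I(\delta)=\mathcal I(1-\delta)$, both $\delta$ and $1-\delta$ have an increasing density with respect to the ${\rm Beta}(\alpha,\beta)$ distribution. So both dominate it stochastically, and
$$\E\delta_\ast^{-a}\ls2\,\frac{\Gamma(\alpha-a)\Gamma(\alpha+\beta)}{\Gamma(\alpha)\Gamma(\alpha+\beta-a)}\ls2\Big(\frac{2(\alpha+\beta)}{\alpha-a}\Big)^a\ls\Big(\frac{CN}n\Big)^a.$$
Here we used that $\ln(x/2)\ls(\ln\Gamma)'(x)\ls\ln x$ for $x\gr1$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:volume}$]
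Let $\kappa(\delta)=|M_\delta(\mu)|/|M_\delta(\gamma_n)|$. By Theorem~\ref{th:identity},
$$V(\mu,N)/V(\gamma_n,N)=\E\kappa(\delta),$$
with $\delta$ as in Lemma~\ref{lem:beta}. By \eqref{eq:inclusion} we have $\kappa(\delta)=\kappa(1-\delta)$. So Theorem~\ref{th:ulam} gives $\delta_\ast^{C_0}\ls\kappa(\delta)\ls\delta_\ast^{-C_0}$ for an absolute constant $C_0\gr1$. The lower bound follows from Jensen's inequality and Lemma~\ref{lem:beta} with $a=\frac12$. If $n\gr2C_0$, the upper bound follows from Lemma~\ref{lem:beta} with $a=C_0$. If $n<2C_0$, then \eqref{eq:balls} gives $\kappa(\delta)\ls C\delta_\ast^{-1/2}$, and we take $a=\frac12$ again.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:simplex}$]
Since $\sqrt{\det\Cov(\mu_K)}=L_K^n|K|$, Theorem~\ref{th:volume} states that
$$\mathcal S(K,N)=(eN/n)^{O(1)}L_K^n\,V(\gamma_n,N).$$
We apply this to $K$ and to $S_n$.
\end{proof}

\subsection{Expected number of facets}

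For Theorem~\ref{th:facets} we need a lower bound to go with Corollary~\ref{cor:det}. We use the slicing theorem \cite{KL} in the form that an isotropic log-concave density on $\R^k$ is bounded by $C^k$.

\begin{proposition}\label{prop:two-sided}
If $\nu$ is regular and $D=D(\nu\|\mu)$, then $|\ell(\nu)|\ls C(\sqrt{nD}+D+1)$.
\end{proposition}

\begin{proof}
The upper bound for $\ell(\nu)$ is Corollary~\ref{cor:det}. For the lower bound let $\mu^s$ be the probability measure proportional to $e^{-s|x|^2/2}d\mu(x)$, and set
$$\eta(s)=D(\mu\|\mu^s)=\frac{ns}2+\ln\E e^{-s|X|^2/2}.$$
Applying Corollary~\ref{cor:det} with $\mu^s$ as the reference measure, we get
$$\eta'(s)=\frac12\Big(n-\int|x|^2d\mu^s\Big)\ls\frac12\big(n-\tr\Cov(\mu^s)\big)\ls-\ell(\mu^s)\ls C\sqrt{n\eta(s)}.$$
Since $\eta(0)=0$, it follows that $\eta(s)\ls Cns^2$. By the Gibbs principle, $D\gr\frac s2(n-\int|x|^2d\nu)-\eta(s)$. Optimizing in $s$ gives
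\begin{equation}\label{eq:lower-shell}
n-\int|x|^2d\nu\ls C\sqrt{nD}.
\end{equation}

Let $\lambda_1\ls\cdots\ls\lambda_n$ be the eigenvalues of $\Cov(\nu)$, and let $E_k$ be the span of the first $k$ eigenvectors. Relative entropy decreases under projections. So we may apply \eqref{eq:lower-shell} to the marginals on a $(k-1)$-dimensional subspace of $E_k$ that is orthogonal to ${\rm bar}(\nu)$. This gives
$$\sum_{i\ls k}(1-\lambda_i)\ls1+C\sqrt{kD}\qquad(1\ls k\ls n).$$
Hence the eigenvalues in $(\frac12,1]$ contribute at least $-C(1+\sqrt{nD})$ to $\ell(\nu)$, and the number $k$ of eigenvalues in $(0,\frac12]$ is at most $C(1+D)$. For this $k$, the marginal of $\mu$ on $E_k$ has density at most $C^k$. The entropy of the marginal of $\nu$ on $E_k$ is at most $\frac12\sum_{i\ls k}\ln(2\pi e\lambda_i)$. Therefore $D\gr-\frac12\sum_{i\ls k}\ln\lambda_i-Ck$, which completes the proof.
\end{proof}

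\begin{proof}[Proof of Theorem~$\ref{th:facets}$]
We may assume that $n$ is large. Fix $\delta$ and $\theta$, and set $q=\ln(1/\delta_\ast)$ and $t=t_\delta(\theta)$. Let $s$ and $A$ be as in \eqref{eq:transfer}. Chernoff's bound gives
$$D(\mu_{s\theta}\|\mu)=st-\Lambda(s\theta)\ls q.$$
By \eqref{eq:transfer} and Lemma~\ref{lem:section}, $\det\Gamma_\theta(t)=e^{O(\sqrt n)}\det A/\ip{A\theta}{\theta}$. We apply Proposition~\ref{prop:two-sided} to $\mu_{s\theta}$ and to its marginal on $\R\theta$, and obtain
$$|\ln\det\Gamma_\theta(t)|\ls C(\sqrt{nq}+q).$$
Theorem~\ref{th:volume}, for $n$ points in dimension $n-1$, shows that the volume $v$ in \eqref{eq:BP} satisfies
$$\E v\approx V(\gamma_{n-1},n)\sqrt{\det\Gamma_\theta(t)}=V(\gamma_{n-1},n)\det\Gamma_\theta(t)\,e^{O(\sqrt{nq}+q)}.$$
By \eqref{eq:dupin}, $\int g^{n-1}\det\Gamma\,d\theta$ is the surface area of $\delta M_\delta$. By \eqref{eq:inclusion}, \eqref{eq:balls} and Theorem~\ref{th:ulam}, this surface area equals $n\omega_n\mathcal I(\delta)^{n-1}e^{O(q)}$. Now we take $\chi=1$ in \eqref{eq:BP} and compare with the same formula for $\gamma_n$. We get
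$$\E e^{-C(\sqrt{nq}+q)}\ls\frac{F(\mu,N)}{F(\gamma_n,N)}\ls\E e^{C(\sqrt{nq}+q)},$$
where $\delta$ has density proportional to $\mathcal I(\delta)^{n-1}(1-\delta)^{N-n}$.

Let $L=\ln(eN/n)\ls n$ and $a=2C\sqrt{n/L}$. Then $C(\sqrt{nq}+q)\ls aq+C\sqrt{nL}$, and $\frac12\ls a\ls\frac{n-1}2$ for large $n$. Lemma~\ref{lem:beta} in dimension $n-1$ gives $\E e^{aq}\ls e^{C'aL}$. This proves the upper bound, and the lower bound follows from it by Jensen's inequality.
\end{proof}

\subsection{Concluding remarks}

\begin{remark}\label{rem:sharp}\rm
The factor $(eN/n)^C$ in Theorem~\ref{th:volume} cannot be replaced by $(eN/n)^{o(1)}$ as $N/n\to\infty$. For every convex body $K$ we have $L_K\gr c$, and hence
$$V(\mu_K,N)\ls|K|\ls C^n\sqrt{\det\Cov(\mu_K)}.$$
On the other hand, Theorem~\ref{th:identity} gives $V(\gamma_n,N)\gr(c\alpha)^{n/2}$ for $N=\lceil e^{\alpha n}\rceil$ and $\alpha\gr2$. If $\alpha$ is a large absolute constant, the ratio in Theorem~\ref{th:volume} is at most $2^{-n}\ls N^{-c}$. In particular, $e^{o(n)}$ is the natural limit for the universality of the volume radius. Whether the simplex remains extremal on the exponential scale for $N=e^{\alpha n}$ is left open.
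\end{remark}

\begin{remark}\rm
The marginals of an isotropic log-concave measure are isotropic and log-concave, and a projection of $K_N$ is the random polytope of the corresponding marginal. By Kubota's formula and Theorem~\ref{th:volume}, for every $1\ls k\ls n$ the expected $k$-th intrinsic volume of $K_N$ is therefore within a factor $(eN/k)^C$ of its Gaussian value.
\end{remark}

\footnotesize
\begin{thebibliography}{99}

\bibitem{AKM} S.~Artstein-Avidan, B.~Klartag and V.~Milman, \emph{The Santal\'o point of a function, and a functional form of the Santal\'o inequality}, Mathematika 51 (2004), 33--48.

\bibitem{BK} K.~Balasubramanian and S.~Kasiviswanathan, \emph{A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures}, arXiv:2610.07728.

\bibitem{BB} I.~B\'ar\'any and C.~Buchta, \emph{Random polytopes in a convex polytope, independence of shape, and concentration of vertices}, Math. Ann. 297 (1993), 467--497.

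\bibitem{BKL} P.~Bizeul, B.~Klartag and J.~Lehec, \emph{Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture}, arXiv:2610.05474.

\bibitem{BCG} S.~Bobkov, G.~Chistyakov and F.~G\"otze, \emph{Concentration and Gaussian Approximation for Randomized Sums}, Springer, 2023.

\bibitem{BLR} K.~J.~B\"or\"oczky, G.~Lugosi and M.~Reitzner, \emph{Facets of high-dimensional Gaussian polytopes}, J. Geom. Anal. 34 (2024).

\bibitem{BC} S.~Brazitikos and G.~Chasapis, \emph{Sharp estimates for the Cram\'er transform of log-concave measures and geometric applications}, arXiv:2405.07253.

\bibitem{BGP} S.~Brazitikos, A.~Giannopoulos and M.~Pafis, \emph{Half-space depth of log-concave probability measures}, arXiv:2201.11992.

\bibitem{BGVV} S.~Brazitikos, A.~Giannopoulos, P.~Valettas and B.-H.~Vritsiou, \emph{Geometry of Isotropic Convex Bodies}, Math. Surveys Monogr. 196, Amer. Math. Soc., 2014.

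\bibitem{BP} S.~Brazitikos and M.~Pafis, \emph{Many facets in random polytopes from product and log-concave measures}, arXiv:2608.26692.

\bibitem{DGT} N.~Dafnis, A.~Giannopoulos and A.~Tsolomitis, \emph{Asymptotic shape of a random polytope in a convex body}, J. Funct. Anal. 257 (2009), 2820--2839.

\bibitem{DL} L.~Dalla and D.~G.~Larman, \emph{Volumes of a random polytope in a convex set}, in Applied Geometry and Discrete Mathematics, Amer. Math. Soc., 1991, 175--180.

\bibitem{DT} C.~De Lellis and P.~Topping, \emph{Almost-Schur lemma}, Calc. Var. Partial Differential Equations 43 (2012), 347--354.

\bibitem{El} R.~Eldan, \emph{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal. 23 (2013), 532--569.

\bibitem{EK} R.~Eldan and B.~Klartag, \emph{Dimensionality and the stability of the Brunn--Minkowski inequality}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 13 (2014), 975--1007.

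\bibitem{Gi} A.~Giannopoulos, \emph{On the mean value of the area of a random polygon in a plane convex body}, Mathematika 39 (1992), 279--290.

\bibitem{GT} A.~Giannopoulos and N.~Tziotziou, \emph{Moments of the Cram\'er transform of log-concave probability measures}, arXiv:2503.19528.

\bibitem{Gr} H.~Groemer, \emph{On the mean value of the volume of a random polytope in a convex set}, Arch. Math. 25 (1974), 86--90.

\bibitem{HSW} H.~Huang, B.~Slomka and E.~Werner, \emph{Ulam floating bodies}, J. London Math. Soc. 100 (2019), 425--446.

\bibitem{Kl} B.~Klartag, \emph{On convex perturbations with a bounded isotropic constant}, Geom. Funct. Anal. 16 (2006), 1274--1290.

\bibitem{KL} B.~Klartag and J.~Lehec, \emph{Affirmative resolution of Bourgain's slicing problem using Guan's bound}, Geom. Funct. Anal. 35 (2025).

\bibitem{KM} B.~Klartag and E.~Milman, \emph{Centroid bodies and the logarithmic Laplace transform -- a unified approach}, J. Funct. Anal. 262 (2012), 10--34.

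\bibitem{KoM} G.~Koshevoy and K.~Mosler, \emph{Lift zonoids, random convex hulls and the variability of random vectors}, Bernoulli 4 (1998), 377--399.

\bibitem{LV} Y.~T.~Lee and S.~Vempala, \emph{Eldan's stochastic localization and the KLS conjecture: isoperimetry, concentration and mixing}, Ann. of Math. 199 (2024), 1043--1092.

\bibitem{Le} B.~Letwin, \emph{The KLS constant is $O(\log^{1/4}n)$}, arXiv:2607.24164.

\bibitem{OA} OpenAI, \emph{A sharp entropy bound and the simplex inequality for isotropic constants}, preprint, October 2026, \texttt{github.com/openai/math}.

\bibitem{Paf} M.~Pafis, \emph{Cram\'er transform, half-space depth and threshold phenomena for convex bodies}, arXiv:2608.29972.

\bibitem{Pa} G.~Paouris, \emph{Concentration of mass on convex bodies}, Geom. Funct. Anal. 16 (2006), 1021--1049.

\bibitem{Sch} R.~Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, second edition, Cambridge University Press, 2014.

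\bibitem{SW} R.~Schneider and W.~Weil, \emph{Stochastic and Integral Geometry}, Springer, 2008.

\end{thebibliography}

\medskip

\noindent{\bf Keywords:} log-concave probability measures, random polytopes, Sylvester's problem, Cram\'er transform, Ulam floating bodies, half-space depth.

\smallskip

\noindent{\bf 2020 MSC:} Primary 60D05; Secondary 52A22, 52A23, 52A40, 60E15.

\end{document}
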